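# Approximating crossing numbers without degree restrictions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Exact algorithms for the crossing number and its variants are efficient only while the number of crossings is small. Beyond this range one has to approximate. The best published ratio that we know of, due to Chuzhoy and Tan, is $2^{O(\log^{7/8}n\log\log n)}\cdot\mathrm{poly}(\Delta)$ for $n$-vertex graphs of maximum degree $\Delta$. We give a randomized polynomial-time algorithm with ratio $\log^{O(1)}n$ for all graphs, with no dependence on the degree. The algorithm splits the graph into subinstances whose cost can be compared directly with an optimal drawing, and whose embedding choices interact only through parity equations.

## 1 Introduction

The *crossing number* $\mathrm{cr}(G)$ is the least number of edge crossings in a drawing of the graph $G$ in the plane. Schaefer's survey [22] describes the large literature on this parameter and its variants.

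Computing $\mathrm{cr}(G)$ is NP-hard [12] and APX-hard [5]. Deciding $\mathrm{cr}(G)\le k$ is fixed-parameter tractable [15]. The frameworks of Münch and Rutter [19], Hamm, Klute and Parada [16], and Colin de Verdière and Hliněný [9] extend this to drawings with topological restrictions. All these algorithms need $k$ to be small, which leaves the question of what can be achieved in polynomial time.

Leighton and Rao [18] and Even, Guha and Schieber [11] find drawings with $(n+\mathrm{cr}(G))\cdot\mathrm{poly}(\Delta\log n)$ crossings. The additive $n$ dominates when $G$ is close to planar. Up to factors $\mathrm{poly}(\Delta\log n)$, the ratio was then reduced to $n^{9/10}$ [6], to $\sqrt n$ [17], to $n^{1/2-\Omega(1)}$ [7], and by Chuzhoy and Tan [8] to $2^{O(\log^{7/8}n\log\log n)}$. They also point out that no non-trivial ratio was known for unbounded degree.

**Contribution.** We show that the crossing number of every graph can be approximated within a polylogarithmic factor. This improves the dependence on $n$ and removes the dependence on $\Delta$. We do not optimize the exponent, which is large.

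**Algorithm overview.** There are two obstacles. The first is that a recursion which loses a polylogarithmic factor per level loses too much overall. We build a hierarchy of clusters that are well connected both inside and outside, and compare each subinstance directly with the optimal drawing. The losses then add up over the levels. This settles the problem when the cyclic order of the edges at each vertex is prescribed.

The second obstacle is to choose these orders. Two vertices joined by many parallel subgraphs have to order them consistently, even when they lie in different subinstances. We split vertices so that every such decision is made inside one subinstance. The remaining interaction is a system of two-variable parity equations. An approximate solution orients triples of edges, but need not give cyclic orders. We round it with QuickSort, using shared pivots.

Several ingredients come from Chuzhoy and Tan [8]. These are the separation of clusters by internal and external routers, well-linked decompositions with outgoing paths, routers with small squared congestion, and the use of Gomory–Hu trees [14] to find chains of clusters. Random copies of $K_5$ are used in a similar way by Biswal, Lee and Rao [3]. Parity equations for planarity belong to Hanani–Tutte theory [23], and Buchin et al. [4] relate flips in trees to Min-UnCut. QuickSort on tournaments was analyzed in [1, 2].

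**Outline.** Section 2 collects notation and tools, and Section 3 states the results. Section 4 treats prescribed cyclic orders. Section 5 splits vertices, Section 6 sets up the parity equations, and Section 7 rounds their solution. Section 8 lists open problems.

## 2 Preliminaries

Graphs may have parallel edges and loops. Edges have positive integer weights, equal to $1$ unless stated otherwise. A pair $\{e,e'\}$ has weight $w(e)w(e')$. We write $e(X,Y)$ for the number of edges between $X$ and $Y$, $e(X)$ for the number inside $X$, and $\mathrm{vol}(X)$ for the degree sum.

The input $G$ is connected and has $m$ edges. Fix $m_0=m^{O(1)}$ bounding the size and total weight of all graphs we construct. Let $L=\log m_0$, which we may assume to exceed any given constant, and let $\varepsilon=L^{-4}$. We write $X\lesssim Y$ for $X\le L^{O(1)}Y$ with an absolute exponent. All constructions take polynomial time.

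Let $J$ be a graph with vertex weights $w\ge0$. Vertices of positive weight are *terminals*, and
$$\hat w(X)=w(X)-\max_{s\in X}w(s).$$
The *congestion* of a family of random walks with multiplicities is the largest expected number of traversals of an edge. We call $J$ *$\beta$-routable* if each terminal $s$ has a random walk, counted $w(s)$ times, such that all endpoints have the same distribution and the congestion is at most $\beta$. Joining two such walks at a common endpoint connects any supply and demand bounded by $O(w)$ with congestion $O(\beta)$. We call this *mixing*. A cut $(A,B)$ is *$a$-sparse* if both sides have positive weight and $e(A,B)\le a\min(w(A),w(B))$.

**Theorem 1.** *The following can be computed in polynomial time.*

- *(a) An $a$-sparse cut, or walks showing that $J$ is $O(L/a)$-routable* [18].
- *(b) For edge lengths of total at most $1$ and $r>0$, a partition into sets of diameter at most $r$ with $O(L/r)$ edges between them* [18].
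- *(c) A linear map that assigns to every demand vector of a connected graph a flow meeting it, with congestion $O(L)$ times the optimum* [21].
- *(d) For a connected multigraph with polynomially bounded integer lengths $\ell\ge0$, a spanning tree $T$ with $\sum_{uv\in E}\mathrm{dist}_T(u,v)\lesssim\sum_e\ell(e)$* [10].
- *(e) For weighted equations $x=\pm y$ over $\{\pm1\}$, an assignment that violates $O(L)$ times the minimum weight* [13].

A set $A\subseteq V(J)$ is *outward* if the edges leaving $A$ can each send one unit through $J-A$ to the terminals, with congestion at most $1$ and each terminal $s$ receiving at most $\varepsilon w(s)$. When we pass to $J[A]$, every leaving edge adds $1$ to the weight of its end in $A$. An outward set of $J[A]$ is outward in $J$ if $A$ is, because flow that arrives at a leaving edge can continue along the flow of that edge.

**Lemma 2.** *Let the weights be integers with sum $b$, let $\delta\le\varepsilon$, and let $\varphi(x)=x+\delta x\ln x$. We can partition $V(J)$ into outward $O(L/\delta)$-routable sets $A_i$, with $t_i$ leaving edges, such that $\sum_i\varphi(w(A_i)+t_i)\le\varphi(b)$. In particular $\sum_it_i=O(\delta L)(b-w(A_j))$ for every $j$.*

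*Proof.* Start with one set, and repeatedly apply Theorem 1(a) with $a=\delta/10$ to a current set. Suppose it returns a cut. While one side has a subset $Y$ whose edges to the other side exceed its edges to the rest of its own side by more than $\varepsilon w(Y)$, move $Y$ across. The cut stays $a$-sparse. Afterwards both sides are outward by the max-flow min-cut theorem, and we split the set.

If the lighter side has weight $p$ and the cut has $t\le\delta p/10$ edges, the sum of the potentials $\varphi$ changes by at most $6t-\delta p\ln2<0$. The last claim follows from $\sum t_i\le\delta\sum w(A_i)\ln(b/w(A_i))$. ∎

### 2.1 Specific Problem Definitions

A *rotation system* prescribes the clockwise order of the half-edges at every vertex [20].

> **Crossing Number.** *Input:* a graph $G$. *Task:* draw $G$ with the fewest crossings.

> **Crossing Number with Rotation System.** *Input:* a graph $G$ and a rotation system $\rho$. *Task:* draw $G$ with the fewest crossings, respecting $\rho$.

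## 3 Certifying Few Crossings

For a circulation $C$, let $C(a)$ be the flow leaving a vertex through the half-edge $a$. Cut each cyclic order of $\rho$ into a linear order. The *intersection form*
$$\omega(C,C')=\tfrac12\sum_v\ \sum_{a<b\text{ at }v}\bigl(C(a)C'(b)-C(b)C'(a)\bigr)$$
is the algebraic intersection number on the surface defined by $\rho$. It is integral, so it is also defined modulo $2$.

Let $\mathbb F$ be $\mathbb R$ or $\mathbb F_2$. A set $M$ of pairs of edges is an *$\mathbb F$-certificate for $\rho$* if $\omega$ agrees on circulations with an alternating matrix over $\mathbb F$ supported on $M$. We call $M$ *admissible* if it is an $\mathbb F_2$-certificate for some rotation system. We use four standard facts.

- **(F1)** The crossing pairs of a drawing are a certificate for its rotation system over both fields.
- **(F2)** Contracting a non-loop edge preserves $\omega$. Deleting edges restricts it.
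- **(F3)** Let $T$ be a spanning tree with fundamental cycles $C_g$. There is a drawing respecting $\rho$ in which $T$ is uncrossed and any two other edges $g,h$ cross $|\omega(C_g,C_h)|\le1$ times.
- **(F4)** Two graphs can be *glued* at two vertices with mirror-image rotations, by deleting these vertices and joining corresponding half-edges. Intersection forms add under gluing. Drawings can be glued without new crossings.

**Theorem 3.** *A randomized polynomial-time algorithm draws every graph $G$ with an expected number of at most $\log^{O(1)}m\cdot\mathrm{cr}(G)$ crossings.*

For simple graphs the ratio is $\log^{O(1)}n$. Repetition gives the bound with high probability. The proof finds a rotation system with a small certificate and then applies the following theorem.

**Theorem 4.** *Given $G$ and $\rho$, a randomized polynomial-time algorithm finds a drawing respecting $\rho$. Its expected number of crossings is $\lesssim|M|$ for every admissible $M$ that is a certificate for $\rho$ over one of the two fields.*

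**Remark.** The algorithm is not given $M$. By (F1), any certificate becomes admissible after adding $\mathrm{cr}(G)$ pairs.

**Corollary 5.** *Crossing Number with Rotation System has a polylogarithmic approximation.*

## 4 Solving the Case of a Prescribed Rotation System

### 4.1 Contracting Random Trees

Let $F$ be a forest in a graph $H$. Suppose that, for circulations, the flow on each edge of $F$ is expressed as an integer combination of the flows on edges outside $F$. Every other edge expresses itself. A pair $\{g,h\}$ outside $F$ *touches* $\{e,e'\}$ if the coefficients of $g,h$ in the expressions for $e,e'$ form a nonsingular matrix. Let $M/F$ be the set of pairs that touch a pair of $M$. If $M$ is a certificate for $H$, then $M/F$ is one for $H/F$.

For a spanning tree the expressions are unique, and touching means $C_g(e)C_h(e')\ne C_g(e')C_h(e)$. By the Cauchy–Binet formula, contracting the tree in stages can only enlarge the final set of pairs.

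A random forest is *cheap* if $\mathbb E\,w(M/F)\lesssim w(M)$ for every admissible $M$. A constant number of cheap stages is cheap.

**Lemma 6.** *Let $J$ be $\beta$-routable with total weight $b$. We can sample a vertex $v$ and an acyclic flow $f$ that sends $w(s)$ from each $s$ to $v$, such that one of the following holds.*

- *(i) $\mathbb E f(e)^2=O(\beta^2L^2)$ for all $e$.*
- *(ii) $\mathbb E f(e)\le\beta$ for all $e$, and every admissible set for $J$ has $\Omega(b^2/\beta^2)$ pairs.*

*Proof.* Let $\pi=w/b$. Mixing gives a random path $P$ between two independent $\pi$-random terminals with $\Pr[e\in P]\le2\beta/b$. Let $p$ be the probability that two independent copies of $P$ share a vertex.

Suppose $p\le1/30$. Sample five terminals and independent paths $P_{ij}$ between them. Assume that paths with disjoint index pairs are vertex-disjoint. In any drawing, the total number of crossings between such paths is odd [24]. Two alternating matrices that represent the same form modulo $2$ differ by a sum of terms $\partial v\wedge e$, where $\partial v$ is the cut around a vertex $v$. Such a term does not affect this parity, because the three paths whose indices avoid $k,l$ form a cycle. So every admissible $M$ has a pair joining two of these paths. Hence
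$$1\le15\bigl(p+2|M|(2\beta/b)^2\bigr).$$
We obtain (ii) by conditioning the given walks on a common random endpoint $v$.

Suppose $p>1/30$. Let $q$ be the distribution of a common vertex of the two paths, given that one exists. For a set $A$ with $\pi(A)\le1/2$, put $x=2\beta\,e(A,V\setminus A)/b$. Then $\pi(A)\le x$ and
$$q(A)\le30\Pr[P\text{ meets }A]^2\le120x^2.$$
Let $\sum_vq_vh_v^2\le1$. By Cauchy–Schwarz, the demand $\sum_vq_vh_v(\pi-\mathbf 1_v)$ sends at most $12x$ across this cut. It can therefore be met with congestion $24\beta/b$.

Let $f_v$ be the flow that Theorem 1(c) assigns to $b(\pi-\mathbf 1_v)$. By linearity, $|\sum_vq_vh_vf_v(e)|=O(\beta L)$ for all such $h$. Maximizing over $h$ gives (i) for $v\sim q$. In both cases we finally cancel cycles. ∎

Given an acyclic flow $f$ to $v$, let each vertex with outflow choose an outgoing edge, independently and in proportion to $f$. The result is the *random tree* of $J$. In our applications the weights belong to half-edges, called *ports*. Let $X_a$ be the tree path from port $a$ to $v$. The *load* of $e$ is the weight of the ports $a$ with $e\in X_a$. Its mean is $f(e)$. The *determinant load* of $\{e,e'\}$ is the weight of the pairs of ports whose paths have a nonzero minor on $e,e'$.

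**Lemma 7.** *Given $f$, the determinant load of $\{e,e'\}$ has mean at most $2f(e)f(e')$. Consequently, it is cheap to contract independent random trees in disjoint $L^{O(1)}$-routable subgraphs, if their ports include all their half-edges on surviving non-loop edges.*

*Proof.* Let $Y_a,Y_b$ be the parts of $X_a,X_b$ before they meet. A nonzero minor requires that one of $e,e'$ lies on $Y_a$ and the other on $X_b$, or the same with $a,b$ exchanged. Given $X_b$, the path $Y_a$ is an independent walk stopped on $X_b$. Thus
$$\Pr[e\in Y_a,\ e'\in X_b]\le\Pr[e\in X_a]\Pr[e'\in X_b].$$
Summing proves the first claim.

Express each tree edge by the ports behind it. A pair $\{e,e'\}$ then produces expected weight at most $2(w(e)+f(e))(w(e')+f(e'))$. By independence, or by Cauchy–Schwarz in case (i), the mean of this is $\lesssim w(e)w(e')$. It remains to consider the pairs inside one subgraph in case (ii). Together they produce only pairs of its ports, of total weight at most $b^2$. By (ii), this is $\lesssim$ the number of those pairs. ∎

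### 4.2 Hierarchies of Pieces

A *piece* $P$ is an induced subgraph of $G$ together with weighted half-edges, called *strands*. The weight $w(s)$ of a vertex is the total weight of its strands. The graph $P^+$ joins all strands to a new vertex $z$.

To *split* $P$, we partition its vertices. Each part $A$ becomes a child. A part may be *anchored* at a vertex $u\notin A$. Its child is then $P[A+u]$, with a new copy of $u$, and this copy is joined to $u$ by a *virtual edge* of some weight $x$. The children must be edge-disjoint. Every virtual edge, and every edge lying in no child, gives a strand at both of its ends. The strands of $P$ stay at their original vertices. Contracting each child in the resulting version of $P^+$ gives the *local graph* $H_P$.

An anchored child comes with an *entry distribution* on the edges from $u$ to $A$. We require $x\Pr[e]\lesssim1$, and that $P[A]$ is $L^{O(1)}$-routable when each such edge adds $x\Pr[e]$ to the weight of its end. The random tree of this child is the random tree of $P[A]$ together with one random entry edge. So the copy of $u$ is a leaf, and Lemma 7 applies.

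A *hierarchy* starts from $G$ with a single strand and splits pieces until only single vertices remain. We regard that strand as a pendant edge added to $G$. Every piece $P$ has an independent random tree $T_P$, whose ports are its strands.

A *route* of a strand of $P$ is a random walk in $G$ that starts at the strand's vertex, leaves $V(P)$ at once and never returns. Its endpoint must be independent of its first edge, with the same distribution for all strands of $P$. A hierarchy is *valid* if:

- all pieces are $L^{O(1)}$-routable;
- every piece with at least two vertices has routes of congestion $\lesssim1$, with the strand weights as multiplicities;
- the first edge of a strand has the same distribution in all pieces containing the strand. For a strand from an edge of $G$, it is that edge. For a virtual edge, at its end $u$, it follows the entry distribution.

Routes are used only in the analysis. Sample a first edge once for each strand. For a virtual edge at its end $u$, use the entry edge of the child's random tree. A rotation system $\rho$ of $G$ now induces *reference rotations*. At a vertex, each strand takes the place of its first edge. A contracted child gets the rotation obtained by deleting its non-tree edges and contracting its tree. The vertex $z$ of $P^+$ gets the mirror image of the rotation of the contracted $P$.

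**Lemma 8.** *Let the hierarchy be valid and $M$ admissible for $G$. For a piece $P$ that is split, let $\chi(P)$ count the pairs of $M$ with an edge in $P$. There are random sets $M_P$ of pairs in $P^+$ and $M'_P$ of pairs in $H_P$, both of expected weight $\lesssim\chi(P)$, with $M_P$ independent of $T_P$. Whenever $M$ is an $\mathbb F$-certificate for $\rho$, they satisfy the following for the reference rotations.*

- *(i) If $C$ is a circulation in $P$, $C'$ one in $P^+$, and $\omega(C,C')\ne0$ in $\mathbb F$, then a pair of $M_P$ joins their supports.*
- *(ii) $M'_P$ is an $\mathbb F$-certificate for $H_P$.*

*Proof.* Sample the routes of $P$ conditioned on their first edges and on one common random endpoint. Replacing strands by routes maps circulations of $P^+$ to circulations of $G$. Take the matrix supported on $M$, keep only the entries with at least one index in $E(P)$, and pull it back to a matrix $\eta$ on $P^+$. Its support lies in the set $M_P$ consisting of

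- the pairs of $M$ inside $P$, and
- the pairs $\{e,k\}$ such that $M$ pairs $e\in E(P)$ with an edge on the route of $k$.

This set has expected weight $\lesssim\chi(P)$. We have $\omega(C,C')=\eta(C,C')$ whenever $C$ lies in $P$, which gives (i).

Let $\bar C$ be the circulation on $T_P$ and the strands that agrees with $C$ on the strands. Then $C-\bar C$ lies in $P$. The tree and the strands form a plane graph, so $\omega(\bar C,\bar C')=0$. Hence
$$\omega(C,C')=\eta(C,C')-\eta(\bar C,\bar C').$$
The last term arises from $\eta$ by deleting the non-tree edges of $P$ and contracting $T_P$. By the proof of Lemma 7, the resulting pairs have expected weight $\lesssim\chi(P)$. Together with $M_P$ they form a certificate for $P^+$. Now delete the non-tree edges of the children and apply Lemma 7 again. ∎

Pairs of $M$ with both edges outside $P$ play no role here. This is why the routes of different pieces may overlap arbitrarily.

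### 4.3 Finding a Split

**Lemma 9.** *There are fixed $\beta_1,\beta_2\lesssim1$ with the following property. Every $L^{O(1)}$-routable piece $B$ with at least two vertices can be split, without anchors, into $\beta_1$-routable children with at most $|V(B)|/2$ vertices each. If $B$ has routes of congestion $\Gamma$, each child with at least two vertices has routes of congestion $\max(\Gamma,\beta_2)$, with the required first edges. Moreover, we can sample a cheap spanning tree of $H_B$, even after loops are added.*

Treat a strand of weight $w$ as $w$ parallel edges to $z$. Call a set $U\not\ni z$ *exposed* if each edge leaving $U$ starts a random walk that never returns to $U$, all with the same endpoint distribution. The congestion must be at most $1$ on the edges at $z$, and $\lesssim1$ elsewhere.

**Lemma 10.** *Let $H$ be connected and loopless, with distinct vertices $z,c$. We can find disjoint sets $W_0\ni z,\ W_1,\dots,W_n\ni c$ with the following properties.*

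- *(a) For $i\ge1$, $H[W_i]$ is $\lambda$-routable for the weights $\deg_H$, where $\lambda\lesssim1$. For $0<i<n$ we have $|W_i|\ge2$.*
- *(b) With congestion $O(1)$, the vertices outside all $W_i$ can send their degrees to $W_1\cup\dots\cup W_n$ avoiding $W_0$. The vertices of $W_0-z$ can likewise send theirs to $z$ inside $W_0$.*
- *(c) Either some $W_i$ with $0<i<n$ is exposed, or for every $0<i<n$ a cut of size $O(e(W_i,W_{i+1}))$ separates $W_0,\dots,W_i$ from $W_{i+1},\dots,W_n$.*

*Proof.* **The sets.** Let $\gamma=1/(CL)$ for a large constant $C$. Start with the sets $\{z\}$ and $\{c\}$. While some set $Y$ of unused vertices has $e(Y)>\gamma\,\mathrm{vol}(Y)$, which a maximum flow detects, apply Lemma 2 to $H[Y]$ with weights $\deg_H$ and $\delta=\varepsilon$. Some part contains an edge, and we take it as a new set. At the end,
$$e(Y)\le\gamma\,\mathrm{vol}(Y)\quad\text{for every set $Y$ of unused vertices.}\tag{1}$$

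Next, as long as possible, add an unused vertex to $W_0$ if at least half of its edges go there, or to another set if at least a $2\gamma$ fraction does. By (1), any set $Y$ of vertices added to $W_i$ has at least $\gamma\,\mathrm{vol}(Y)$ edges to $W_i\setminus Y$. For $W_0$ it has at least $\mathrm{vol}(Y)/3$. This gives (a) and the second part of (b). By induction, the edges leaving $W_0$ also extend to edge-disjoint paths to $z$.

Peel the still unused vertices in layers. Each layer consists of those with at most $1/8$ of their edges to unpeeled vertices. By (1) there are $O(L)$ layers. Each vertex has at least $3/8$ of its edges going to earlier layers or to sets other than $W_0$. Define a walk that follows a random such edge until it reaches a set. Starting one walk per half-edge gives congestion at most $4$, since $(1+4/8)\cdot\frac83=4$. This completes (b). For large $C$, a walk from an unused vertex ends in any given set with probability at most $1/4$.

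**The order.** Extend both ends of every edge not inside a set by independent walks. This gives random paths between the sets, of congestion at most $5$. An edge leaving $W_0$ is used only by its own path. Form a graph on the sets, in which the capacity of a pair is the expected number of paths joining it, multiplied by $480$ unless the pair contains $W_0$.

A flow in this graph lifts to $H$ by (a) and the paths in $W_0$. The lift has congestion at most $1$ at $z$ and $\lesssim1$ elsewhere. Condition the walks of the edges leaving a set $W\ne W_0$ on not returning to $W$. They then deliver to each other set at most the capacity of the pair, and at most twice the expected number of paths. If these deliveries can be routed within the capacities to one common set, avoiding $W$, then $W$ is exposed.

Take a Gomory–Hu tree. If a leaf contains neither $z$ nor $c$, a maximum flow to its neighbor shows that it is exposed. Otherwise the tree is a path $W_0,\dots,W_n$.

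Let $0<i<n$. The two minimum cuts next to $W_i$ route their capacities to $W_{i-1}$ and to $W_{i+1}$ within their own sides. So $W_i$ is exposed if the capacity passing over it is at least the smaller of its deliveries to the left and to the right. Assume that this fails for all $i$.

Among the paths not starting in $W_0$, let $N_i$ be the expected number passing over $W_i$, and $s_i$ the expected number joining an index $\le i$ to an index $>i$. Let $A_i$ be the expected number of paths from $W_0$ to an index $>i$. With $N_n=0$, our assumption gives
$$480N_i+A_i\le2s_i,\qquad 480N_{i+1}\le2s_i+A_i\le4s_i.$$

Put a vertex on the left if its walk ends at an index $\le i$ with probability at least $1/2$. Let $k$ be the number of edges in this cut that have no end in $W_0$. Then $s_i\le5k$. Each of these edges, unless it joins $W_i$ to $W_{i+1}$, gives a path over $W_i$ or $W_{i+1}$ with probability at least $1/8$. Hence
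$$k-e(W_i,W_{i+1})\le8(N_i+N_{i+1})\le k/2.$$
The cut has at most $2A_i\le20k$ further edges. This proves (c). ∎

*Proof of Lemma 9.* Fix $\delta\le\varepsilon$ with $\delta\lambda L$ small, and let $\beta_1=O(L/\delta)$ be as in Lemma 2.

**Partitioning around a given part.** Let $c$ be a proper $\beta_1$-routable subset of $V(B)$. Start from $c$ and singletons. Contract the parts in $B^+$ and apply Lemma 10. If some $W_i$ is exposed, so is the union of its parts, by mixing inside the other parts. Merge these parts and refine their union by Lemma 2. The new parts are outward, so they are exposed with the same congestion.

To see that this terminates, consider the sum of $\varphi$ over the boundary sizes of the parts. Refining does not increase it. By (a), all vertices of $W_i$ but one have at least a $1/(2\lambda)$ fraction of their edges inside $W_i$. Let $r$ be their total degree. Merging changes the sum by at most $-2e(W_i)+O(\delta L)r\le-1$. So we eventually reach the second alternative of (c).

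**The tree.** We now contract all vertices other than $z$ in four cheap stages.

1. Contract random trees in $W_1,\dots,W_n$.
2. For $0<i<n$, contract a uniformly random edge between $W_i$ and $W_{i+1}$, expressed by the other edges of the cut in (c). The choices are independent, and each edge is replaced by expected weight $O(1)$.
3. Contract a random tree for the first flow in (b).
4. By the second flow in (b), all remaining ports can be routed to the terminals of $B$ with load $O(w)$. Since $B$ is routable, Lemma 7 applies once more.

**Balancing.** Partition $B$ around an arbitrary vertex. While the last partition has a part with more than $|V(B)|/2$ vertices, treat this part as a piece and partition it around a vertex. Let $U$ be the last piece partitioned. Exposure passes through these steps without loss, because its congestion at $z$ is at most $1$.

If $U\ne B$, partition $B$ around $c=U$ and replace $U$ by its parts. For the tree, apply the four stages to $U$ and then to $B$. Finally contract one strand, chosen in proportion to its weight and expressed by the other strands.

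To turn exposure into routes, replace each arrival at $z$ by the route of the strand used. Replace each departure by a reversed route with the same endpoint. The congestion outside $B$ is then at most $\Gamma$. ∎

*Proof of Theorem 4.* Subdivide loops and apply Lemma 9 recursively. This gives a valid hierarchy of depth $O(L)$. There are no virtual edges, so the reference rotations are computable from $\rho$. Draw each local graph by (F3) with a cheap spanning tree, and glue the drawings by (F4). By Lemma 8, the expected number of crossings is $\lesssim\sum_P\chi(P)=O(L|M|)$. ∎

## 5 Splitting Vertices

A *block* is an $L^{O(1)}$-routable piece $B$ that is a single vertex or has the following property. For each vertex $u$ there is a distribution over triples $(x,\kappa,(Q_s))$ such that:

- $x\ne u$ is a vertex;
- $\kappa\le w$ is a nonnegative integer weighting of $V(B)-u$ with $\kappa(X)\ge\hat w(X+u)$ for all $X\subseteq V(B)-u$;
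- for $\kappa(s)>0$, $Q_s$ is an $s$–$x$ path in $B-u$, and these paths with multiplicities $\kappa$ have expected congestion $\lesssim1$.

**Proposition 11.** *Let $U$ be a $\beta_1$-routable piece with routes of congestion $\Gamma$. We can split it in $O(L)$ levels into blocks such that the following holds.*

- *(i) All pieces meet the validity conditions. Their routes have congestion at most $(1+O(L^{-2}))\max(\Gamma,\beta_3)$ for a fixed $\beta_3\lesssim1$.*
- *(ii) The flow on each virtual edge is a signed sum of flows on cut edges and strands of $U$, whose total weight is at most that of the virtual edge.*
- *(iii) All cut edges can simultaneously send one unit each to the terminals of $U$, with congestion $\lesssim1$ and each terminal $s$ receiving at most $2w(s)$.*

### 5.1 The Procedure

A partition of $V(P)-u$ with $t$ edges between its classes is *$\alpha$-sparse at $u$* if $t<\alpha\,\hat w(V(P)\setminus S)$ for every class $S$.

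**Lemma 12.** *For a given $u$, we can find either a partition that is $\alpha$-sparse at $u$, or a distribution as above with congestion $O(L^2/\alpha)$.*

*Proof.* By linear programming duality and the ellipsoid method, it suffices to do the following. Given edge lengths of total $1$ in $P-u$, find a sparse partition or a pair $(x,\kappa)$ with $\sum_s\kappa(s)\,\mathrm{dist}(s,x)=O(L^2/\alpha)$.

The function $g(X)=\hat w(X+u)$ is monotone and supermodular. For a given $x$, let $\kappa$ be its increments in order of decreasing distance from $x$. This $\kappa$ is feasible, and its cost is
$$\int_0^\infty g(\{s:\mathrm{dist}(s,x)>r\})\,dr.$$

For $r=1,\frac12,\dots$ down to $1/m_0$, take the partition of Theorem 1(b). For $r=1$ take the components. If none of these partitions is sparse, each has a class $S_r$ whose complement has $g=O(L/(\alpha r))$. For $r=1$ the complement has $g=0$.

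If consecutive classes $S_r$ always intersect, choose $x$ in the last one. Then $S_r$ lies within distance $2r$ of $x$, and each scale contributes $O(L/\alpha)$.

Otherwise, let $r$ be the largest scale with $S_r\cap S_{r/2}=\emptyset$, and let $x$ be the heaviest vertex of $S_r$. Then $w(S_r-x)\le g(S_r)=O(L/(\alpha r))$. So the set of all vertices other than $x$ has $g=O(L/(\alpha r))$, and the scales up to $2r$ contribute $O(L/\alpha)$ in total. The larger scales are handled as before. ∎

Let $w_2(P)$ be the second largest terminal weight of $P$, and $N(P)$ the weight outside its two heaviest terminals. Put
$$\psi(x)=x(m_0/x)^\varepsilon,\qquad\mu(X)=\sum_{s\in X}\psi(w(s)),\qquad\Phi(X)=\mu(X)-\psi(w(X)).$$
The function $\psi$ is concave, and $x\le\psi(x)\le(1+O(L^{-3}))x$ for integers $x\le m_0$. The function $\Phi$ is monotone in the weights, grows by at most $2$ per added unit, and satisfies $\Phi(X)\ge\varepsilon\hat w(X)/2$. Merging a subset $Y$ into one terminal lowers both $\mu$ and $\Phi$ by $\Phi(Y)$.

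Let $D=O(L)$ be the depth bound proved below. Choose $\alpha_0$ to be a sufficiently small inverse power of $L$, in particular at most $1/(8\beta_1)$. Choose $\delta_0=O(L\alpha_0)$ so that the sets of Lemma 2 are $1/(8\alpha_0)$-routable. Let $\alpha=\alpha_0^4$ and $a_d=(2-d/D)\alpha_0$.

A *call* at depth $d$ on a piece $Q$ maintains a *remainder* $P$, initially $Q$. It makes an *edge move* if Theorem 1(a) finds an $a_d$-sparse cut of $P$. It makes a *vertex move* if Lemma 12 finds a partition that is $\alpha$-sparse at some $u$. When neither happens, $P$ is a block and becomes the last child of $Q$.

For an edge move let $g=w$ and $\delta=\delta_0$. For a vertex move work in $P-u$, and let $g(X)=\hat w(X+u)$ and $\delta=\alpha$. A move has five steps.

1. While a class is not outward, the max-flow min-cut theorem gives a set $Y$ whose transfer into that class lowers the number $t$ of cut edges by more than $\varepsilon w(Y)$. Transfer it. The weight moved is at most $t/\varepsilon$, so the partition stays sparse up to a factor $2$.
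2. Choose a class to keep. If $w_2(P)\ge N(P)$ and one class contains both heaviest terminals, keep that class. Otherwise keep a class with the most vertices.
3. Refine the other classes by Lemma 2. Call a resulting part $A_i$ with $t_i$ leaving edges *good* if $w(A_i)>0$ and $t_i\le\sqrt\delta\,w(A_i)$.
4. In a vertex move, let $y_i=\min(w(A_i),w(P)-w(A_i))$ for each good part. Test whether the terminals in $A_i$ can send $y_i$ units to the other terminals of $P$, with edge capacities $1/a_d$ and terminal capacities $w$. If not, the minimum cut is $a_d$-sparse, and we make an edge move with it instead.
5. Remove the good parts from $P$ and make a call at depth $d+1$ on each. In a vertex move, anchor $A_i$ at $u$ by a virtual edge of weight $x_i=y_i+t_i$.

Let $t^*$ be the number of cut edges after step 3, and $A$ the union of the good parts. By Lemma 2, $t^*$ is $O(\delta L)$ times the $g$-value of the union of the refined classes. The parts that are not good have total weight at most $2t^*/\sqrt\delta$. Hence
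$$t^*=O(\delta L)\,g(A).\tag{2}$$
For a vertex move we also have
$$t^*=O(\alpha L)\,N(P),\qquad t_i\le\sqrt\alpha\,y_i.\tag{3}$$
For the first bound, sparsity at the class containing the heaviest terminal other than $u$ gives $t=O(\alpha N(P))$. By step 2, the values $\hat w$ of the refined classes sum to at most $2N(P)$. For the second bound, sparsity at the class containing $A_i$ and Lemma 2 give $t^*=O(\alpha L)(w(P)-w(A_i))$.

By (2), no move increases $\mu(P)$. A recursive call either halves $|V|-1$, or has total weight at most $\frac34w(P)$. In all cases the weight grows by a factor at most $1+O(L^{-3})$ per level. So the depth is $O(L)$.

From the flow in step 4, discard the paths that use one of the $t_i$ cut edges. At least $y_i-t_i/a_d\ge(1-\varepsilon)x_i$ units remain, and they pass through $u$. Their parts in $A_i+u$ define the entry distribution and show that the child is routable as required.

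The flow on the virtual edge is determined by the $t_i$ cut edges and the strands on either side. By induction this proves Proposition 11(ii).

### 5.2 Counting Cut Edges

**Lemma 13.** *For every vertex $r$, a call on $Q$ and its descendants cut at most $\alpha_0L^{O(1)}\Phi(Q-r)$ edges. The exponent does not depend on $\alpha_0$.*

*Proof.* We first show that the call itself cuts $\alpha_0L^{O(1)}N(Q)$ edges.

Call $Q$ *heavy* if $w_2(Q)>L^8N(Q)$. Mark its two heaviest terminals if it is heavy, and its heaviest terminal otherwise. When a part with a marked terminal is anchored at $u$, mark $u$.

Assume for now that no edge move separates two marked terminals. Let $\mu'$ be the $\mu$-value of the unmarked terminals. By (2), a move lowers $\mu'$ by $\Omega(\varepsilon t^*/(\delta_0L))$, unless it merges two marks or is an edge move that removes a mark. There are at most two such exceptions. Each has $t^*=O(\delta_0L\mu')$, by (3) or by Lemma 2 and step 2. So the call cuts $O(\alpha_0L^6)$ times the initial $\mu'$ edges. The initial $\mu'$ is $O(N(Q))$ if $Q$ is heavy, and $O(L^8N(Q))$ otherwise.

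To justify the assumption, we claim that in a heavy piece at depth $d$, every cut between the marked terminals has at least
$$\bigl(a_d+\alpha_0/(2D)\bigr)\,w_2(Q)\tag{4}$$
edges. For $d=0$ and for children of edge moves, this follows from routability.

In an anchored heavy child, the copy of $u$ is marked. Otherwise the two marked terminals would have made step 2 keep their class. So $w_2(Q)\le x_i$. The flow of step 4 shows that the cut has at least $a_{d-1}(y_i-N(Q))-t_i$ edges, which implies (4).

Now consider the first move that would separate the marks. Until then, cuts between them have lost only $O(\alpha_0L^6N(Q))$ edges. The side with the lighter mark has weight at most $w_2(Q)+O(N(Q))$. By (4) such a cut is not $a_d$-sparse. Step 1 preserves $a_d$-sparsity of cuts, so there is no such move.

Since $\Phi(Q-r)\ge\varepsilon N(Q)/2$, the call itself cuts $\alpha_0L^{O(1)}\Phi(Q-r)$ edges. To sum over the recursion, we pass the excluded vertex $r$ along as follows.

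- In a vertex move, a child containing $r$ excludes $r$, and the remainder then excludes $u$. The other children exclude their copy of $u$.
- In an edge move, a piece not containing $r$ excludes nothing.

By the merging identity for $\Phi$, a move raises the sum of these values by $O(t^*)$. The sum over all calls of one depth therefore grows by a factor $1+\alpha_0L^{O(1)}$ per level, and the lemma follows. ∎

### 5.3 Maintaining Routes

*Proof of Proposition 11(i) and (iii).* Consider a call on $Q$. By induction, (iii) holds for its recursive calls. We maintain for each strand $k$ of the remainder a *share* $c(k)$ and a random walk through the removed parts to a strand of $Q$. They satisfy three invariants.

- $(1-\varepsilon)w(k)\le c(k)\le4w(k)$.
- The shares at each vertex $s$ sum to at least $\psi(w(s))$.
- The walks with multiplicities $c(k)$, together with one unit from every edge cut so far, load each strand $k$ of $Q$ by at most $(1+O(L^{-3}))w(k)$. This includes the edges cut in recursive calls.

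Initially, we divide $\psi(w(s))$ proportionally among the strands at $s$.

Consider a removed part $A_i$, whose old strands have total share $c_i$. Let $n_i$ be $t_i$ plus the number of edges cut in its recursive call and below. By Lemma 13,
$$n_i\le2t_i+\alpha_0L^{O(1)}\Phi(A_i).$$
Reserve $n_i$ units for these edges. Give share $2$ to each new strand of the remainder that comes from a cut edge. Give the virtual edge, if there is one, share $\min(c_i-2t_i-n_i,\ 4x_i)$.

All these amounts can be routed inside $A_i$ to its old strands, in proportion to their shares, and continue along their walks. For this we use mixing, the entry flow, and (iii) for the recursive call. The congestion in $A_i$ increases by an additive $L^{O(1)}$.

The first invariant holds because $A_i$ is good. For the second, only $u$ needs attention. Its weight grows by at most $w(A)+\sum t_i$. By (2) and the superadditivity of $\Phi$,
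$$\Phi(A+u)\ge4\sum t_i+\sum n_i.$$
So the shares at $u$ suffice if none of them is truncated to $4x_i$. Truncation implies $y_i=w(P)-w(A_i)$. The new weight of $u$ is then at most $3x_i$, and this share alone suffices. The third invariant gives (iii).

Appending the routes of $Q$ to the walks gives routes for the current remainder, and in particular for the final block. The strands of a removed child get their routes as follows.

- Old strands keep their routes.
- Cut edges follow their outward flows, which avoid $A_i+u$.
- The strand at the copy of $u$ follows the flow of step 4 from $u$ to the terminals outside $A_i$.

In the last two cases, the walk continues along the route of a strand at the terminal reached, as it was before the move. The load on these routes is at most $1+O(\varepsilon)$ times their shares. So each level multiplies the congestion outside $Q$ by $1+O(L^{-3})$. On the edges of $Q$, the congestion is at most a fixed $\beta_3$. This proves (i). ∎

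## 6 Encoding the Embedding Choices

The graph $G$ with one strand is a block. Starting from it, we alternate Lemma 9 and Proposition 11. The number of vertices halves in each round, so this gives a valid hierarchy of depth $O(L^2)$. From now on, $M$ and the reference rotations come from an optimal drawing. Thus $\sum_P\chi(P)\lesssim\mathrm{cr}(G)$.

For a block $B$ with at least two vertices, glue the local graphs from $B$ down to the next blocks, and call the result $J_B$. By Lemma 8, the graphs $J_B$ have certificates of total expected weight $\lesssim\mathrm{cr}(G)$.

Each $J_B$ has a cheap spanning tree, obtained in three stages.

1. Contract the virtual edges created in this round. By Proposition 11(ii), this costs nothing.
2. Contract a random tree in each child of $B$. Its ports are routable by Proposition 11(iii).
3. Contract the tree of Lemma 9.

Now replace every non-singleton block $B'$ in $J_B$ by a copy of $T_{B'}$, and replace $z$ by a mirrored copy of $T_B$. The spanning tree extends through these copies. Represent each non-tree edge of weight $w$ by two pendant edges and $w$ copies of the tree path between them. These paths are the *chords* of a *tree instance*.

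An *orientation* $\tau$ assigns a sign to every ordered triple of edges at a node, alternating under permutations. Two chords with different paths that meet give equations as follows.

- Suppose their common path has an edge. At its two ends, let $c,c'$ be its end edges. Let the first chord continue along $a,a'$ and the second along $b,b'$. The equation is $\tau(c,a,b)=-\tau(c',a',b')$.
- Suppose they meet in one node, which they pass through $a,b$ and $c,d$. The equation with *pivot* $ab$ is $\tau(a,b,c)=\tau(a,b,d)$. There is also one with pivot $cd$.

A pair of chords is *violated* if one of its equations fails. For an orientation given by a rotation system, these are exactly the pairs that cross in (F3).

Every node of a tree $T_B$ occurs in two tree instances, except for the root block. We need to coordinate its two copies.

### 6.1 Listing the Edges at a Shared Node

The *elements* at a node $u$ of $T_B$ are its tree edges, called *branches*, and its strands, which form its *fan*. The weight $w_j$ of a branch is that of the strands behind it. Let $W=w(B)$.

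We will list the elements as $1,2,\dots$, with the fan last. For a branch $j\ge2$, let $R_j$ be the weight of the later elements. Elements $1$ and $j$ divide the reference rotation into two arcs. Let $m_j$ be the smaller of the weights of the later elements in these two arcs.

**Lemma 14.** *We can sample the lists so that*
$$\mathbb E\min\Bigl(W^2,\ \sum_u\sum_jm_j\min(w_j,R_j)\Bigr)\lesssim\chi(B).$$

*Proof.* **The lists.** Fix $u$. For each element $k$, choose independently a *leg* $P_k$. This is the tree path from $u$ through $k$ to a strand chosen in proportion to weight, including that strand. Sample $(x,\kappa,(Q_s))$, and write $|\kappa|$ for the total of $\kappa$. Then sample terminals $s_1,s_2,\dots$ in proportion to $\kappa$.

*Step* $i$ consists of $Q_{s_i}$ and, if $s_i$ is the first sample in its branch, the tree path from $s_i$ to $u$. List the branch of $s_1$ first. Traverse step 1 towards $x$ and the later steps away from $x$. Append a branch when its leg is first met outside $u$. Every branch with a sample gets listed. At most one branch has $\kappa=0$, and then the fan is empty. We list that branch last.

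**Witnesses.** Let $k,k'$ be later than $j$ and on opposite sides of it. The steps up to the moment when $j$ is listed, together with $P_j$, contain a closed walk through the elements $1$ and $j$. It meets the cycle $P_k\cup P_{k'}$ only at $u$, where the two alternate. By Lemma 8(i), a pair of $M_B$ joins $P_k$ or $P_{k'}$ to $P_j$ or to one of these steps.

We may assume that before this step no sample lay in the arc from $k$ through $j$ to $k'$. Otherwise apply the argument to the first such sample, with its tree path in place of $P_j$.

We have $m_j\le2\sum w_kw_{k'}/R_j$, summed over these pairs $k,k'$. We charge each resulting term of $m_j\min(w_j,R_j)$ to its witness. Up to constant factors, the charges are as follows.

A witness between $P_j$ and $P_k$ receives at most
$$\min(w_j,W-w_j)\min(w_k,W-w_j-w_k)=O\bigl(w_jw_k(W-w_j-w_k)/W\bigr).\tag{5}$$

For a witness between step $i$ and $P_k$, let $Y$ be the set of other elements in the maximal arc around $k$ that has no earlier sample. If $k$ has an earlier sample, $Y$ is empty. Let $y_j$ be the weight of the elements of $Y$ after $j$. Since $R_j\ge w_k+y_j$, the charge is at most
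$$\min(w_k,w(Y))\sum_{\text{branches }j\in Y}\min(w_j,y_j)\ \le\ 2\min(w_k,w(Y))\min(\kappa(Y),N_k).\tag{6}$$
Here $N_k$ is the weight of all elements except $k$ and the heaviest other one. For the inequality, note that the sum is at most twice the weight of $Y$ without its heaviest branch, and at most the weight of $Y$ without its fan elements. The defining property of $\kappa$ then applies.

**Summing over steps.** A unit of $\kappa$ at $\kappa$-distance $d$ from $k$ stays in $Y$ for $O(|\kappa|/d)$ steps in expectation. So $\sum_i\mathbb E\kappa(Y)=O(L|\kappa|)$, and (6) sums in expectation to $O(L|\kappa|)\min(w_k,W-w_k)$.

If $k$ is a branch, this improves to $O(L|\kappa|)\min(w_k,N_k)$. To see this, let $h$ be the heaviest other element. We have $w(Y)\le2N_k$ unless $w_h>N_k$ and both $k$ and $h$ are unsampled. Since $\kappa(k)+\kappa(h)\ge\min(w_k,w_h)$, the latter state lasts at most $|\kappa|/\min(w_k,w_h)$ steps in expectation. Each such step is charged $O(\min(w_k,w_h)N_k)$.

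**Summing over nodes.** Let $e$ be a tree edge or a strand, and let $a(e)$ be the weight of its lighter side. Consider the nodes $u$ on one side of $e$, and let $C$ be the weight of the other side. If $k$ is the element at $u$ leading to $e$, then $\Pr[e\in P_k]=C/w_k$.

Root this side at $e$. Then $N_k$ is the weight of the children of $u$ other than the heaviest, so $\sum_uN_k=O(L)(W-C)$. Nodes with $w_k<W/2$ exist only if $C<W/2$. They form a path along which $w_k$ grows by $N_k$ at each node. These two observations give
$$\sum_u\frac C{w_k}\min(w_k,N_k)\lesssim a(e).$$
Consequently, if each step uses an edge $e'$ with probability at most $\theta/|\kappa|$, the pair $\{e,e'\}$ receives total expected charge $\lesssim\theta\,a(e)$. For the paths $Q_s$, the mean of $\theta$ is $\lesssim1$. Also $a(e)$ is at most the load of $e$, or its weight if $e$ is a strand.

In the remaining witnesses, both $e$ and $e'$ are tree edges or strands, and $u$ lies between them. Let $A$ be the weight beyond $e'$, $C$ the weight beyond $e$, and $S=W-A-C$.

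- The charges (5) sum to $O(ASC/W)$.
- The tree paths of the steps have $\theta\le A$, so they contribute $\lesssim A\,a(e)$. Each branch has only one such path, and the values $N_k$ between the two edges sum to at most $S$. So by (6) they also contribute $O(S\,a(e))$.

Both contributions are therefore $\lesssim$ the product of the two smallest of $A,S,C$. This product is at most the determinant load of $\{e,e'\}$.

Now sum over $M_B$, which is independent of $T_B$. In case (i) of Lemma 6, Lemma 7 gives the claim. In case (ii) we have $W^2\lesssim\chi(B)$. ∎

### 6.2 The Parity System

At a node that is a singleton block, every triple has its own variable. At a shared node we use the following variables.

- Each branch $j\ge2$ has a variable $f_j$.
- Call $j$ *dominant* if $w_j>R_j$. There are $O(L)$ dominant branches. For dominant $j$, each $k>j$ has a variable $b_{jk}$. For the other branches, $b_{jk}$ stands for $f_j$.
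- For $i<j<k$ with $j$ a branch, we set $\tau(i,j,k)=b_{jk}$.
- If $j,k$ are in the fan, then $\tau(i,j,k)$ is a single variable for all branches $i$. Triples inside the fan have their own variables.

The variables $f$ and $b$ are common to the two copies of the node, and are negated in the mirrored copy. The variables of the last kind are private to each copy.

We include the equations of all pairs of chords, with one change. If two chords meet only in a shared node and use at most two fan elements there, we keep only the equation whose pivot avoids the last of their four elements.

Call $k$ *exceptional at $j$* if $b_{jk}\ne f_j$. In that case all pairs $\{k,i\}$ with $i>j$ are *dirty*. For dominant $j$ we add the equation $b_{jk}=f_j$. Its weight is the number of pairs of chords that touch one of these pairs $\{k,i\}$, counted in both copies.

An assignment determines an arrangement of the elements at a shared node. Start after element $1$ and treat the branches $j=2,3,\dots$ in turn, each inside the interval reserved at the previous step. Reserve side $f_j$ of $j$ for the later elements that have not been exceptional so far. Put the elements that are exceptional for the first time at $j$ on the other side, in list order. If $j$ itself was placed earlier, use an empty placeholder for it. The last interval holds the *regular*, that is never exceptional, fan elements.

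Replace the node by a binary tree with the orientation of this arrangement. The regular fan elements hang from one new *fan node*, which keeps the private variables. We call the results the *expanded instances*.

For a node $x$, let $\mathrm{op}(x)$ be the least number of crossing pairs among the pairs of chords that meet only in $x$, over all rotations at $x$.

**Lemma 15.** *Apply Theorem 1(e) to this system. Let $K$ be the number of violated pairs in the expanded instances. Then $\mathbb E[K+\sum_x\mathrm{op}(x)]\lesssim\mathrm{cr}(G)$.*

*Proof.* We first claim that, for any assignment, a pair of chords touching no dirty pair is violated in the expanded instance exactly when one of its equations in the system fails.

A triple $i<j<k$ with $j$ a branch has orientation $b_{jk}$ in the arrangement, unless $j$ or $k$ is exceptional before $j$. In that case $\{j,k\}$ is dirty. A triple with at least two fan elements is represented correctly unless one of those is exceptional. This settles chords that use three elements at the node, since they touch all three pairs.

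Suppose they use four elements $i<j<k<l$. They touch every pair with one element from each chord.

- If $j$ is in the fan, an exceptional fan element among the four forms a dirty pair with a fan element of the other chord.
- If $j$ is a branch and one chord uses $k,l$, the equation compares $b_{jk}$ and $b_{jl}$. An error makes $\{j,k\}$ or $\{j,l\}$ dirty.
- Otherwise the equation uses the triple $i,j,k$ and a triple containing $k,l$. An error makes $\{k,l\}$ dirty, or both $\{j,k\}$ and $\{j,l\}$.

This proves the claim. So $K$ is at most the violated weight of the computed assignment.

Next we exhibit a good assignment. Let $f_j$ be the side of the weighted majority of the later elements in the reference rotation. Read all other variables from that rotation, cut at element $1$.

At each shared node, take the dirty pairs and the pairs $\{j,k\}$ with $j$ not dominant and $k$ in its minority. They have weight at most $\sum_jm_j\min(w_j,R_j)$. The arrangement differs from the reference order only on these pairs. Replace each of them by all pairs of strands behind it. By Lemma 14, the resulting sets have total expected weight $\lesssim\mathrm{cr}(G)$.

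Add these sets to the certificates of the graphs $J_B$. Let $\mathcal X$ be the set of pairs of chords that touch the enlarged certificates. The spanning trees are cheap and independent of them, so $\mathbb E|\mathcal X|\lesssim\mathrm{cr}(G)$.

By the claim, only pairs in $\mathcal X$ have failing equations. Only they contribute to the weights of violated equations $b_{jk}=f_j$. Each contributes $O(L)$ times, because it touches pairs of elements at no more than two nodes. So this assignment has expected violated weight $\lesssim\mathrm{cr}(G)$, and so does the computed one.

It remains to bound $\mathrm{op}$, which is zero at nodes of degree at most three. At singleton blocks, use the reference rotation. At a fan node, order the fan elements as in the reference, with the additional edge in the place of element $1$. A pair that crosses there but not in the reference has a chord through a branch or through an element that is exceptional in the computed assignment. In the second case the pair is counted in the violated weight. In the first case the branch separates the two fan elements of the other chord. One of them is in its minority, and so the pair is in $\mathcal X$. ∎

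## 7 Rounding to a Rotation System

**Proposition 16.** *Given a tree instance and an orientation $\tau$ with $K$ violated pairs, we can sample a rotation system that agrees with $\tau$ at all nodes of degree three. Its expected number of crossing pairs is $\lesssim K+\sum_x\mathrm{op}(x)$.*

Given a tournament and a random priority order, QuickSort picks the element of highest priority as pivot, splits the others by their comparison with it, and recurses. A *module* is a set whose members compare identically with each outside element. The output restricted to a module equals the output on that module alone. Reversing the tournament reverses the output.

**Lemma 17.** *A fixed element lies in $O(L)$ recursive calls in expectation. Reversing one comparison changes the relative order of $O(L)$ pairs in expectation.*

*Proof.* Let $g$ lie in a call of size $n$. At least $(n-1)(n-3)/4$ pairs lie on a common side of $g$. In each such pair, one member separates the other from $g$ when chosen as pivot. So the next call containing $g$ has expected size at most $3n/4$. This gives the first claim, and shows that these sizes sum to $O(n)$ in expectation.

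If the comparison of $g$ and $h$ is reversed, the two runs agree until one of them, say $g$, is the pivot of a common call. In a call of size $n$ this has probability $2/n$. It displaces $h$, which changes at most $n$ pairs. Other pairs change only when $h$ becomes a pivot. In a call of size $n'$ that has probability $1/n'$ and affects at most $n'^2$ pairs. The expected change is thus $O(n)$, and the second claim follows. ∎

*Proof of Proposition 16.* **Sorting.** For each node $x$ and edge $c$ at $x$, define a tournament $\sigma^x_c$ on the chords through $c$. Chords that leave $x$ through different edges $a,b$ are compared by $\tau(c,a,b)$. Chords that leave together are compared by transporting their comparison from one fixed end of their common path, reversing it across each edge and each node. For two copies of one chord, we start from an arbitrary comparison.

The tournaments at the two ends of a tree edge are then opposite, apart from at most $K$ comparisons in the whole tree. Sort all tournaments with one common priority order. By Lemma 17, the resulting orders $<^x_c$ are opposite apart from $O(LK)$ pairs in expectation.

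Fix $x$. Let $\Lambda$ be the multigraph whose vertices are the edges at $x$, with one *link* for each chord through $x$. We may treat its components separately and place them in disjoint arcs, so assume that it is connected. Add an apex joined to each vertex by a *spoke*. Give each vertex $c$ the rotation consisting of its spoke followed by $<^x_c$. Let $C_h$ be the triangle of a link $h$ with the apex.

A rotation at $x$ is a rotation at the apex. With the appropriate choice of clockwise, $\omega(C_g,C_h)\ne0$ means one of two things: the links are disjoint and alternate, or they share a vertex $c$ and the rotation contradicts $<^x_c$. Call such a pair a *defect*. Parallel links form modules with opposite tournaments at their two ends, so they are never defects. At a node of degree three, $\tau$ itself has no defects.

Every crossing pair of chords is a defect at some node or is ordered inconsistently on some tree edge. Let $v(g)$ count the links disjoint from $g$ that form a violated pair with it, and let $K_x=\sum_gv(g)$. Then $\sum_xK_x\le2K$. It suffices to find a rotation at $x$ with $\lesssim K_x+\mathrm{op}(x)$ expected defects.

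**Cycles of $\Lambda$.** For a cycle $Z$ of $\Lambda$, the value $\omega(Z,C_h)$ does not depend on the rotation at the apex. We claim that
$$\mathbb E\,\#\{h:\omega(Z,C_h)\ne0\}=O(L)\sum_{g\in Z}v(g).\tag{7}$$

Call a link *bad* if it forms a violated pair with a link of $Z$ disjoint from it. If $h=cd$ is not bad, then $\tau(c,d,\cdot)$ is constant on each component of $Z-\{c,d\}$.

Call $h$ *spoiled* if, at one of its ends, a bad pivot is chosen in a call that contains $h$ and a link of $Z$. In expectation, a call spoils at most as many links as it contains bad links. By Lemma 17, the expected number of bad or spoiled links satisfies the bound (7). Let $h=cd$ be neither. If it has no end on $Z$, then $\omega(Z,C_h)=0$. So let $c\in Z$, and let $g,g'$ be the links of $Z$ at $c$.

Suppose $d\notin Z$. Let $I$ be the set of links from $c$ to $Z$. Every non-bad link outside $I$ compares identically with all of $I$. Say $h$ precedes $I$. A pivot that separates $g$ from $g'$ in a call containing $h$ belongs to $I$. All non-bad links outside $I$ in its left part precede $I$, so $h$ ends up before both $g$ and $g'$. If there is no such pivot, $h$ is separated from both at once. In either case $h$ does not lie between them, and $\omega(Z,C_h)=0$.

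Suppose $d\in Z$, and let $g=ca$ with $a\ne d$. The output can reverse the comparison of $g$ and $h$ only through a non-bad pivot $f=cp$ that forms a cyclic triangle with them. Then each of the three links separates the other two, so $p\notin\{a,d\}$. Consider the path from $a$ to $d$ in $Z-c$.

- If $p$ is not on this path, then $f$ does not separate $g$ from $h$.
- If $p$ is on this path, then $h$ does not separate $g$ from $f$.

Both cases are impossible, so the comparison is preserved. The same holds at $d$.

Now take either arc of $Z$ between $c$ and $d$. The comparisons of $h$ with its first and last link are opposite. This follows from the constancy of $\tau(c,d,\cdot)$, or from the module property if the arc is a single link. So their contributions to $\omega(Z,C_h)$ cancel. This proves (7).

Apply Theorem 1(d) to $\Lambda$ with lengths $v$, and let $Z_g$ be the fundamental cycles. By (7), the expected number of pairs $(g,h)$ with $\omega(Z_g,C_h)\ne0$ is $\lesssim K_x$.

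**Doubling.** Replace the apex by a mirror image $\Lambda'$ of $\Lambda$, and join each $c$ to its image by a spoke of weight $\deg_\Lambda(c)$. A circulation in this graph has link flows $a$ on $\Lambda$ and $-a'$ on $\Lambda'$, where $a-a'$ is a circulation of $\Lambda$. Identify a link flow $a$ with $\sum_ha_hC_h$. The intersection form of the doubled graph is then
$$\omega(a,b)-\omega(a',b')=\omega(a-a',b)+\omega(a',b-b').$$
Expand $a-a'$ and $b-b'$ in the cycles $Z_g$, and antisymmetrize. This gives an $\mathbb R$-certificate of expected size $\lesssim K_x$.

If rotations are ignored, the doubled graph has a drawing with $2\,\mathrm{op}(x)$ crossings, with $\Lambda$ inside a circle and $\Lambda'$ outside. Replace weights by parallel edges. Theorem 4 then gives a drawing that respects the rotations and has $\lesssim K_x+\mathrm{op}(x)$ expected crossings. Redraw each spoke along a random one of its parallel edges. This does not increase the expected weighted number of crossings.

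Planarize the union of $\Lambda'$ and the spokes. Give each of its segments a length equal to its number of crossings with $\Lambda$. The ends of each link are joined by a path through its mirror image, and the total length of these paths is at most the weighted number of crossings. Apply Theorem 1(d), with each segment repeated once for every path using it. This gives a spanning tree of the planarization in which the total length grows by a factor $\lesssim1$.

This tree has no crossings with itself, and the vertices of $\Lambda$ are leaves of it. Contract all its other vertices to an apex. By (F1) and (F2), the resulting rotation has $\lesssim K_x+\mathrm{op}(x)$ expected defects. ∎

*Proof of Theorem 3.* Delete the loops of $G$, which can be added back without crossings. Build the hierarchy and the expanded instances of Section 6, and apply Proposition 16 to each instance. Contracting the copies of the random trees gives rotation systems for the graphs $J_B$. By Lemma 15, they have $\mathbb R$-certificates of total expected weight $\lesssim\mathrm{cr}(G)$.

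We glue these graphs from the bottom up. The two cyclic orders of the strands of a block are mirror images, except for the order inside each group of regular fan elements. Such a group is consecutive in both orders. In the lower graph it consists of parallel edges between $z$ and one vertex, because strands stay at their vertices in all splits.

Choose one member of each group in proportion to its weight. Move all members next to it at both ends, in the order that the upper graph requires. In the certificate, the chosen edge is replaced by the whole group and the other members are dropped. The expected weight does not increase. The two orders now match, and (F4) applies.

At the root we obtain a rotation system for $G$ with its vertices split. By Proposition 11(ii), the virtual edges can be expressed by edges of $G$ without increasing the weight of the certificate. Contracting them gives a rotation system of $G$ with an $\mathbb R$-certificate of expected size $\lesssim\mathrm{cr}(G)$. Theorem 4 and the remark following it give the drawing. ∎

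## 8 Conclusion

We showed that the crossing number of an arbitrary graph can be approximated within a polylogarithmic factor. The exponent produced by the proof is large, and we leave open how far it can be reduced. It would also be interesting to know which topological restrictions allow such a ratio. Corollary 5 covers prescribed rotation systems. The partially predrawn crossing number studied in [16] is a natural next case. Our vertex splits re-embed parts of the graph, so they need not respect a predrawing.

## References

1. N. Ailon, M. Charikar, A. Newman. Aggregating inconsistent information: ranking and clustering. *J. ACM* 55, 2008.
2. N. Ailon, M. Mohri. An efficient reduction of ranking to classification. *COLT* 2008.
3. P. Biswal, J. R. Lee, S. Rao. Eigenvalue bounds, spectral partitioning, and metrical deformations via flows. *J. ACM* 57, 2010.
4. K. Buchin, M. Buchin, J. Byrka, M. Nöllenburg, Y. Okamoto, R. I. Silveira, A. Wolff. Drawing (complete) binary tanglegrams. *Algorithmica* 62, 2012.
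5. S. Cabello. Hardness of approximation for crossing number. *Discrete Comput. Geom.* 49, 2013.
6. J. Chuzhoy. An algorithm for the graph crossing number problem. *STOC* 2011.
7. J. Chuzhoy, S. Mahabadi, Z. Tan. Towards better approximation of graph crossing number. *FOCS* 2020. arXiv:2011.06545.
8. J. Chuzhoy, Z. Tan. A subpolynomial approximation algorithm for graph crossing number in low-degree graphs. *STOC* 2022. arXiv:2202.06827.
9. É. Colin de Verdière, P. Hliněný. A unified FPT framework for crossing number problems. *ESA* 2025. arXiv:2410.00206.
10. M. Elkin, Y. Emek, D. A. Spielman, S.-H. Teng. Lower-stretch spanning trees. *SIAM J. Comput.* 38, 2008.
11. G. Even, S. Guha, B. Schieber. Improved approximations of crossings in graph drawings and VLSI layout areas. *SIAM J. Comput.* 32, 2002.
12. M. R. Garey, D. S. Johnson. Crossing number is NP-complete. *SIAM J. Algebraic Discrete Methods* 4, 1983.
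13. N. Garg, V. V. Vazirani, M. Yannakakis. Approximate max-flow min-(multi)cut theorems and their applications. *SIAM J. Comput.* 25, 1996.
14. R. E. Gomory, T. C. Hu. Multi-terminal network flows. *J. SIAM* 9, 1961.
15. M. Grohe. Computing crossing numbers in quadratic time. *J. Comput. Syst. Sci.* 68, 2004.
16. T. Hamm, F. Klute, I. Parada. Computing crossing numbers with topological and geometric restrictions. arXiv:2412.13092, 2024.
17. K. Kawarabayashi, A. Sidiropoulos. Polylogarithmic approximation for Euler genus on bounded degree graphs. *STOC* 2019.
18. T. Leighton, S. Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. *J. ACM* 46, 1999.
19. M. Münch, I. Rutter. Parameterized algorithms for beyond-planar crossing numbers. *GD* 2024.
20. M. J. Pelsmajer, M. Schaefer, D. Štefankovič. Crossing numbers of graphs with rotation systems. *Algorithmica* 60, 2011.
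21. H. Räcke. Optimal hierarchical decompositions for congestion minimization in networks. *STOC* 2008.
22. M. Schaefer. The graph crossing number and its variants: a survey. *Electron. J. Combin.*, Dynamic Survey DS21.
23. M. Schaefer. Toward a theory of planarity: Hanani–Tutte and planarity variants. *J. Graph Algorithms Appl.* 17, 2013.
24. E. R. van Kampen. Komplexe in euklidischen Räumen. *Abh. Math. Sem. Univ. Hamburg* 9, 1933.
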